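# The Tate and Bloch conjectures for surfaces of geometric genus zero in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective surface over an algebraically closed field of any characteristic, with $H^2(X,\mathcal O_X)=0$. We prove that its Picard number equals its second Betti number and that its Albanese kernel vanishes. In particular, the Tate conjecture holds for every surface with $p_g=0$ over a finitely generated field. No lifting to characteristic zero is assumed. The proof uses Donaldson-type invariants, computed through Seiberg–Witten invariants, to force the existence of divisors.

## 1. Introduction

Surfaces are smooth and projective, and connected unless stated otherwise. We write $\rho$ for the Picard number, $b_i$ for the $\ell$-adic Betti numbers, and $q=\dim\operatorname{Alb}X=b_1/2$.

**Theorem 1.** *Let $X$ be a surface over an algebraically closed field $k$. Suppose that $H^2(X,\mathcal O_X)=0$ or, more generally, that $\chi(\mathcal O_X)=1-q$. Then:*

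*(a) $\rho=b_2$.*

*(b) The Albanese map, from the integral Chow group of zero-cycles of degree zero to $\operatorname{Alb}(X)(k)$, is an isomorphism.*

If $H^2(\mathcal O_X)=0$, the Picard scheme is smooth, so $\chi(\mathcal O_X)=1-q$. The weaker hypothesis also allows non-reduced Picard schemes, as for non-classical Godeaux surfaces.

**Corollary 2.** *Let $X$ be a geometrically connected surface over a finitely generated field, with $p_g=0$ or, more generally, $\chi(\mathcal O_X)=1-q$. Then the Tate conjecture holds for $X$. If the field is finite, then $\operatorname{Br}(X)$ is finite and the Artin–Tate formula holds.*

### Previous results

Over $\mathbb C$, part (a) is the Lefschetz $(1,1)$ theorem. In characteristic $p$, it follows by specialization if $X$ lifts, and from the classification if $X$ is not of general type. Over finite fields, the Tate conjecture is known for abelian surfaces and products of curves [Ta1] and for K3 surfaces (see [Ma] and its references). It is also known for several families with $p_g=1$ that come from characteristic zero [HYZ, GY]. To my knowledge it was open for arbitrary surfaces of general type with $p_g=0$.

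Part (b) is Bloch's conjecture. Over $\mathbb C$, Bloch, Kas and Lieberman [BKL] proved it outside general type, and a recent OpenAI preprint [OAI] proves it in full. That proof works in the algebraic lattice $H^2(X,\mathbb Z)$, so $\rho=b_2$ is an input. Guletskiĭ [Gu] earlier announced a proof in characteristic zero. He also announced a version in characteristic $p$ which assumes $\rho=b_2$, $b_1=0$, and a model over $\overline{\mathbb F}_p$.

What is new here is Theorem 1 in positive characteristic, with $\rho=b_2$ as a conclusion, and hence Corollary 2 in positive characteristic. The argument also gives a new proof over $\mathbb C$, with no lattice classification and no case division by $K^2$.

### The method and its sources

Brussee [Br] reversed the usual flow of information in Donaldson theory. He computed Donaldson invariants from Seiberg–Witten invariants and used the answer to prove statements of algebraic geometry, including existence theorems. He also evaluated the invariants on classes orthogonal to all divisors, where only the Gaussian factor $e^{Q/2}$ of the Donaldson series survives.

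We follow the first idea, and the transcendental projector $\pi$ of $X$ plays a role similar to that of his class $\omega+\bar\omega$.

1. Localization on rank-two Quot schemes gives relations among Seiberg–Witten invariants.
2. Inserting $\pi$ produces a Gaussian factor, governed by one universal series $V$. If $\pi\ne0$, then $V$ can be inserted freely in the relations, subject only to a degree bound.
3. We construct a polynomial $P$ of degree four involving $V$, such that a power of $P$ kills every term of a relation except a positive one. Hence $\pi=0$.

The algebraic comparison of Donaldson and Seiberg–Witten invariants is due to Mochizuki [Mo] and Göttsche–Nakajima–Yoshioka [GNY]. Relations from Quot schemes of surfaces come from [MOP, OP]. The idea of keeping marked copies of $X$ in these relations, to obtain identities between correspondences, is from [OAI]. We use no result of that paper.

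The main new ingredient is step 3. It was suggested by the appearance of the Eisenstein series $E_2$ in the contact term of [MW]: the polynomial $P$ imitates $E_2^2-E_4$, which vanishes at the cusp. The proof itself uses no modularity.

**Conventions.** In §§2–6, Chow groups have rational coefficients. Line bundles are written additively, $K$ is the canonical class, and $\equiv$ is numerical equivalence. We put $d(L)=L(L-K)/2$. In families, $R\mathrm{Hom}$ is taken relative to the parameter space.

## 2. The transcendental projector

Assume $q=0$. Then each numerical class contains finitely many line bundles, and $CH^1(X)=\operatorname{Num}(X)_{\mathbb Q}$. Choose a point $o$ and dual bases $e_i,e_i^*$ of $CH^1(X)$. Put
$$\pi=\Delta-o\times X-X\times o-\sum_i e_i\times e_i^*\in CH^2(X\times X).$$
This is a symmetric idempotent correspondence. It kills $CH^0(X)$, $CH^1(X)$ and $o$, and
$$\deg(\pi\cdot\Delta)=c_2(X)-2-\rho=b_2-\rho\ge0. \tag{1}$$
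Let $G_0=1$ and
$$G_j=\sum_{\omega}\ \prod_{\{a,b\}\in\omega}\mathrm{pr}_{ab}^*\pi\in CH^{2j}(X^{2j}),$$
where $\omega$ runs over the perfect matchings of $\{1,\dots,2j\}$.

**Lemma 3.** *If $\pi\neq0$, then $G_j\ne0$ for all $j\ge0$.*

*Proof.* We have $G_1=\pi$. For $j\ge2$, intersect $G_j$ with the diagonal in the last two factors and push forward to $X^{2j-2}$. By (1), the matchings containing $\{2j-1,2j\}$ give $(b_2-\rho)G_{j-1}$. Since $\pi\circ\pi=\pi$, the others give $(2j-2)G_{j-1}$. The total coefficient is positive, so induction applies. ∎

## 3. Virtual classes on Quot schemes

We give the constructions explicitly, to make clear that they hold in every characteristic.

### 3.1. Presentations

A *presentation* of a projective scheme $M$ consists of a closed embedding in a smooth projective $Y$ with ideal $J$, a vector bundle $B$ on $M$, and a surjection $B^\vee\to J/J^2$.

It embeds the normal cone $C_MY$ in $B$. Specialization to the normal cone [Fu, §5.2], followed by intersection with the zero section, defines $f^!:CH_*(Y)\to CH_*(M)$. Put $[M]^{\rm vir}=f^![Y]$ and $T^{\rm vir}=T_Y|_M-B$. By [Fu, Example 4.1.8],
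$$[M]^{\rm vir}=\big\{c(T^{\rm vir})^{-1}c(T_Y)\cap s(M,Y)\big\}_{\operatorname{rk}T^{\rm vir}}. \tag{2}$$
The class $c(T_Y)\cap s(M,Y)$ is independent of $Y$ [Fu, Example 4.2.6]. Thus, as Siebert observed, $[M]^{\rm vir}$ depends only on $M$ and the $K$-theory class $T^{\rm vir}$. If $M$ has pure dimension $\operatorname{rk}T^{\rm vir}$, then (2) is a positive combination of its components.

Suppose $\mathbb G_m$ acts on the presentation, with equivariant parameter $t$. Let $Y_0$ and $M_0=M\cap Y_0$ be the fixed schemes. Then $(Y_0,B^{\rm fix})$ presents $M_0$, and after inverting $t$ we have the formula of [GP]:
$$[M]^{\rm vir}=\iota_*\frac{[M_0]^{\rm vir}}{e\big((T^{\rm vir})^{\rm mov}\big)}. \tag{3}$$
Indeed, over any field $[Y]=\iota_*\big([Y_0]/e(N_{Y_0/Y})\big)$ by [EG]. Apply $f^!$, which commutes with pushforward along closed embeddings and with Chern classes. The cone $C_{M_0}Y_0$ lies in $B^{\rm fix}$, so $f^![Y_0]=e(B^{\rm mov})\cap[M_0]^{\rm vir}$. This gives (3).

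### 3.2. Quot schemes

**Lemma 4.** *Let $M$ be the Quot scheme of sequences $0\to S\to\mathcal O_X^r\to Q\to0$, with $Q$ torsion and with fixed numerical Chern classes. Then $M$ has a $GL_r$-equivariant presentation with $T^{\rm vir}=R\mathrm{Hom}(S,Q)$.*

*Proof.* For $m\gg0$, embed $M$ in a Grassmannian $Y$ by $S\mapsto H^0(S(m))\subset H^0(\mathcal O_X(m))^r$. Let $\mathcal E$ be the tautological subbundle, and $\phi:\mathcal E(-m)\to\mathcal O^r$ the evaluation map on $X\times Y$. On $X\times M$ we have an exact sequence
$$0\to R\to\mathcal E(-m)\to S\to0 .$$
Here $R$ is locally free, because $S$ is a flat family of torsion-free sheaves on a smooth surface.

At each point of $M$, we have $\operatorname{Ext}^2(S,Q)=\operatorname{Hom}(Q,S(K))^*=0$. Hence $R^\vee\otimes Q$ has no higher cohomology on the fibres. So $B=\mathrm{pr}_*(R^\vee\otimes Q)$ is a vector bundle compatible with base change, and $T_Y|_M-B=R\mathrm{Hom}(S,Q)$.

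Lift a local section of $R$ to $\mathcal E(-m)$ over the first infinitesimal neighbourhood of $M$, and apply $\phi$. The result lies in $\mathcal O^r\otimes J/J^2$, and its image in $Q\otimes J/J^2$ is independent of the lift. This defines an equivariant map $B^\vee\to J/J^2$. Write its image as $J'/J^2$.

Over the scheme $M'$ defined by $J'$, every relation in $R$ lifts. So $\operatorname{coker}\phi$ is flat over $M'$, by the local criterion of flatness. It defines a morphism $M'\to M$ whose composite with $M\hookrightarrow Y$ is the inclusion of $M'$. Therefore $J'=J$. ∎

### 3.3. Rank one

Assume $q=0$. For $\beta\in\operatorname{Num}(X)$, let $\operatorname{Div}_\beta$ be the scheme of effective divisors of class $\beta$, with universal divisor $\mathcal D$. Lemma 4 gives it a virtual class of dimension $d(\beta)$. Its reduction is the disjoint union of the finitely many linear systems $|L|$ with $L\equiv\beta$. We can therefore write
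$$[\operatorname{Div}_\beta]^{\rm vir}=\sum_{L\equiv\beta}\mathrm{SW}(L)\,[\mathbb P^{d(L)}],$$
where $\mathbb P^{d(L)}\subset|L|$ is a linear subspace, and $\mathrm{SW}(L)=0$ unless $0\le d(L)\le\dim|L|$. These numbers are the algebraic Seiberg–Witten invariants.

The Quot scheme of subsheaves $S\subset\mathcal O_X$ with $c_1(S)\equiv-\beta$ and $c_2(S)=n$ is $\operatorname{Div}_\beta\times X^{[n]}$, with $S=I_Z(-\mathcal D)$ [Fo, §1]. Using $T_{X^{[n]}}=R\Gamma(\mathcal O_X)-R\mathrm{Hom}(I_Z,I_Z)$, we get
$$R\mathrm{Hom}(S,Q)=T^{\rm vir}_{\operatorname{Div}_\beta}+T_{X^{[n]}}-R\mathrm{Hom}(\mathcal O_Z,\mathcal O(\mathcal D)).$$
By Serre duality, the last complex has the class of a vector bundle of rank $n$. On $|L|\times X^{[n]}$ this bundle is $((K-L)^{[n]})^\vee\otimes\mathcal O(1)$, where $(\cdot)^{[n]}$ denotes the tautological bundle.

Adding this bundle to $B$ in the product presentation gives a presentation with the same $T^{\rm vir}$. By (2), the virtual class of the Quot scheme is therefore
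$$\sum_{L\equiv\beta}\mathrm{SW}(L)\ e\big(((K-L)^{[n]})^\vee\otimes\mathcal O(1)\big)\cap[\mathbb P^{d(L)}\times X^{[n]}]. \tag{4}$$

## 4. The Gaussian factor

Introduce variables $t,h_1,h_2$, and put
$$w_1=0,\quad w_2=t,\quad a_i=w_i-h_i,\quad s=a_2-a_1=t+h_1-h_2,\quad \Lambda=\mathbb Q[t,h_1,h_2,s^{-1}].$$
For a $K$-theory class $E$ of rank $r$, write $e(E,a)=\sum_i c_i(E)a^{r-i}$.

For now let $X$ be any surface, possibly disconnected, with line bundles $L_1,L_2$. Put $H=X^{[n_1]}\times X^{[n_2]}$. Let $Z_i\subset H\times X$ be the universal subschemes and $I_i$ their ideals, and put $[Z]=[Z_1]+[Z_2]$. For $i\ne j$ define
$$E_{ij}=R\Gamma(L_i-L_j)-R\mathrm{Hom}\big(I_i,I_j(L_i-L_j)\big).$$
Set
$$\Omega=\frac{\prod_{i,j=1}^2e\big(((K-L_i)^{[n_i]})^\vee,\ w_j-a_i\big)}{e(E_{12},s)\,e(E_{21},-s)}\in CH^*(H)\otimes\Lambda,$$
$$\Theta_m=\sum_{n_1,n_2\ge0}y^{n_1+n_2}\,\mathrm{pr}_{X^m*}\big(\Omega\cdot[Z]_1\cdots[Z]_m\big).$$
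Here $[Z]_l$ is pulled back to $H\times X^m$ using the $l$-th factor.

A *diagonal monomial* on $X^m$ is a product $\prod_b\delta_{b*}(\gamma_b)$ over the blocks $b$ of a partition of $\{1,\dots,m\}$. The map $\delta_b:X\to X^b$ is the small diagonal, and $\gamma_b$ is a monomial in $K,c_2(X),L_1,L_2$.

**Lemma 5.** *Each $y$-coefficient of $\Theta_m$ is a linear combination of diagonal monomials. The coefficients can be chosen to be polynomials over $\Lambda$ in the seven numbers $K^2,c_2,KL_i,L_iL_j$, with polynomials independent of $X,L_1,L_2$ and $k$.*

*Proof.* We use the recursion of Ellingsrud–Göttsche–Lehn [EGL]. Resolve the universal ideal on $X^{[n-1]}\times X$ by vector bundles, $0\to B_1\to B_0\to I\to0$. The scheme $N=\mathbb P(I)$ parametrizes pairs of subschemes $Z\subset Z'$ of lengths $n-1$ and $n$, with residual point $x$. It is the zero scheme of a section of $B_1^\vee(1)$ on $\mathbb P(B_0)$. Let $[N]$ denote the localized top Chern class, of dimension $2n$.

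For the projections $\phi:N\to X^{[n-1]}\times X$ and $\psi:N\to X^{[n]}$, we have
$$\psi_*[N]=n[X^{[n]}],\qquad \phi_*\big(c_1(\mathcal O(1))^i\cap[N]\big)=(-1)^ic_i(-I).$$
The first identity can be checked over the locus of reduced subschemes, which is dense in every characteristic [Fo]. The second is the projective bundle formula.

On $N\times X$ we have $[I_{Z'}]=[I_Z]-[\mathcal O(1)\otimes\mathcal O_\Delta]$, where $\Delta$ is the graph of $x$. Apply this to either factor of $H$. The class $(K-L_i)^{[n_i]}$ changes by $\mathcal O(1)\otimes(K-L_i)|_x$. Each $E_{ij}$ changes by the derived restriction at $x$ of the other ideal or its derived dual, twisted by $\mathcal O(\pm1)$ and by a combination of $K,L_1,L_2$.

Now consider polynomials on $H\times X^m$ in the Chern classes of $(K-L_i)^{[n_i]}$ and $E_{ij}$, and of the pullbacks of $I_i,\mathcal O_\Delta,T_X,L_i$. The operation $\frac1{n_i}\phi_*(\psi^*(\cdot)\cap[N])$ turns such a polynomial into another by a universal rule. It lowers $n_i$ by one, adds a factor $X$, and preserves the pushforward to $X^m$.

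We end on $X^{m+n_1+n_2}$. By Grothendieck–Riemann–Roch, the resulting class is a universal polynomial in diagonals and in $K,c_2,L_1,L_2$. Reduce it to diagonal monomials using $\Delta^2=\delta_*c_2$, and push forward to $X^m$. Blocks disjoint from $\{1,\dots,m\}$ contribute the seven numbers. ∎

For $\gamma\in CH^*(X)$, put $\mu(\gamma)=\mathrm{pr}_{H*}([Z]\cdot\gamma)$. For $\alpha\in CH^1(X)$ and $\eta\in CH^2(X)$, define
$$W=\sum_{n_1,n_2}y^{n_1+n_2}\int_H\Omega\,e^{\mu(\alpha)+\mu(\eta)}=\sum_{m,c}\frac{\deg\big(\Theta_{m+c}\cdot(\alpha^{\times m}\times\eta^{\times c})\big)}{m!\,c!}.$$
By Lemma 5, its coefficients are universal polynomials in twelve numbers: the previous seven, together with $\alpha K,\alpha L_1,\alpha L_2,\alpha^2,\deg\eta$.

The vectors of these numbers realized by disjoint unions of complex surfaces $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$ form a semigroup spanning $\mathbb Q^{12}$. This semigroup is therefore Zariski dense. Also, $W$ is multiplicative under disjoint union. Hence $\log W$ is linear in the twelve numbers.

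Define $U,V\in y\Lambda[[y]]$ as the coefficients of $\deg\eta$ and $\alpha^2/2$ in $\log W$. They are independent of $X,L_1,L_2$ and $k$. As an identity of universal expressions,
$$W\big|_{\alpha K=\alpha L_1=\alpha L_2=0}=W_0\exp\big(U\deg\eta+V\alpha^2/2\big), \tag{5}$$
where $W_0=1+O(y)$ depends only on the seven numbers.

**Proposition 6.** *Let $X$ be connected with $q=0$. The cycle $\pi^{\otimes m}_*\big(\Theta_{m+c}|_{X^m\times o^c}\big)$ has no component of codimension less than $m$. For $m=2j$, its component of codimension $2j$ is $W_0U^cV^jG_j$.*

*Proof.* Expand in diagonal monomials, and consider a block containing one of the last $c$ indices. Since $o\cdot o=0$ and $\pi_*o=0$, it contributes zero unless it is a singleton with $\gamma=1$.

Any other block, of size $b$ and with $\gamma$ of codimension $g$, has codimension $2b-2+g$. Singletons with $g\le1$ are killed by $\pi$. In every remaining case the codimension is at least $b$, with equality only for $b=2$, $g=0$. This proves the first claim.

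In codimension $m=2j$, only the $(2j-1)!!$ perfect matchings remain, and $(\pi\otimes\pi)_*\Delta=\pi$. Let $\kappa$ be the sum of their universal coefficients. The cycle is symmetric, so averaging over permutations shows that it equals $\kappa G_j/(2j-1)!!$.

Next take the universal expression for $\deg\big(\Theta_{2j+c}\cdot(\alpha^{\times2j}\times\eta^{\times c})\big)$ and set $\alpha K=\alpha L_i=0$. Exactly the same monomials survive, giving $\kappa(\alpha^2)^j(\deg\eta)^c$. Comparison with (5) gives $\kappa=(2j-1)!!\,W_0U^cV^j$. ∎

## 5. The auxiliary polynomial

Put $\sigma=h_1+h_2$ and $u=s^2-4U$, and define
$$P=y(t^2-\sigma^2)-(y+2V)u-8yV-12V^2. \tag{6}$$
Give $t,\sigma$ degree one and $y,u,V$ degree two. Then $P$ is homogeneous of degree four. We embed $\Lambda[[y]]$ in $\widehat\Lambda=\mathbb Q[t^{\pm1}][[h_1,h_2,y]]$.

**Proposition 7.** *We have $P=y^2h_1h_2P_0$, where $P_0\in\widehat\Lambda$ has constant term $-24t^{-2}$.*

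*Proof.* The series are universal, so we may compute over $\mathbb C$. Write $\theta=y\,\partial_y$.

**Step 1: a sum over partitions.** Take $X=\mathbb P^2$ with its torus action and trivial $L_i$. The Bott residue formula expresses the equivariant version of $W$ as a product over the three fixed points $v$:
$$\prod_vW^{\rm loc}\big(ye^{\alpha_v+\eta_v};\epsilon_{v1},\epsilon_{v2}\big).$$
Here $\epsilon_{v1},\epsilon_{v2}$ are the tangent weights, and $\alpha_v,\eta_v$ are the restrictions of equivariant lifts. The series $W^{\rm loc}$ is the sum of $y^{n_1+n_2}\Omega/e(T_H)$ over pairs of monomial ideals on $\mathbb A^2$. Put $F_\epsilon=\epsilon_1\epsilon_2\log W^{\rm loc}$.

Take $\alpha=0$ and let $\eta$ be the class of a fixed point. The part of the equivariant $\log W$ linear in $\eta$ is $\theta F_\epsilon$. Equivariant integrals over $H$ are regular in the weights. So $F_\epsilon$ is a power series in $\epsilon_1,\epsilon_2$, and its value $F$ at $\epsilon_1=\epsilon_2=0$ satisfies $\theta F=U$.

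Now take $\eta=0$. The part quadratic in $\alpha$ is $\frac12\sum_v\alpha_v^2\,\theta^2F_{\epsilon_v}/(\epsilon_{v1}\epsilon_{v2})$. Its part of degree zero in the weights is $\frac12\alpha^2\theta^2F$. Thus
$$U=\theta F,\qquad V=\theta^2F. \tag{7}$$

To compute $F$, set $\epsilon_1=-\epsilon_2=\epsilon$, so that $K$ has weight zero. For a partition $\lambda$, let $c(\square)$ be the content of a box and $H_\lambda$ the product of the hook lengths. The tautological bundle has weights $\epsilon c(\square)$, and the tangent space has Euler class $(-\epsilon^2)^{|\lambda|}H_\lambda^2$. Moreover,
$$E_{ij}=\chi(\mathcal O_{Z_i},\mathcal O)+\chi(\mathcal O,\mathcal O_{Z_j})-\chi(\mathcal O_{Z_i},\mathcal O_{Z_j}).$$
It follows that the pairs in which the partition other than the $i$-th is empty contribute $\tau_{f_i}(a_i)$ in total, where
$$\tau_f(z)=\sum_\lambda\frac{(-y/\epsilon^2)^{|\lambda|}}{H_\lambda^2}\prod_{\square\in\lambda}f\big(z+\epsilon c(\square)\big),$$
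$$f_1(z)=-\frac{z(z-t)}{(z-a_2)^2},\qquad f_2(z)=-\frac{z(z-t)}{(z-a_1)^2}.$$
Put
$$\varphi_1=f_1(a_1)=-\frac{h_1(t+h_1)}{s^2},\qquad\varphi_2=f_2(a_2)=\frac{h_2(t-h_2)}{s^2}.$$
For the pair of one-box partitions, each $E_{ij}$ has weights $\pm\epsilon$. That pair contributes $y^2\epsilon^{-4}\varphi_1\varphi_2\,s^4/(s^2-\epsilon^2)^2$.

**Step 2: the first two coefficients.** Write $F=F_1y+F_2y^2+\cdots$. Taking the logarithm gives
$$F_1=\varphi_1+\varphi_2,\qquad F_2=-\frac14\sum_i\varphi_if_i''(a_i)-\frac{2\varphi_1\varphi_2}{s^2}.$$
The partial fraction expansion
$$f_2(z)=-1+\frac{(1+\varphi_2-\varphi_1)s}{z-a_1}+\frac{\varphi_1s^2}{(z-a_1)^2}$$
gives $s^2f_2''(a_2)=2+2\varphi_2+4\varphi_1$, and symmetrically for $f_1$. Therefore
$$s^2F_2=-\tfrac12(F_1+F_1^2)-3\varphi_1\varphi_2.$$
By (6) and (7),
$$[y]P=t^2-\sigma^2-(1+2F_1)s^2=0,$$
$$[y^2]P=-8s^2F_2-4F_1-4F_1^2=24\varphi_1\varphi_2=-24h_1h_2\frac{(t+h_1)(t-h_2)}{s^4}.$$
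It remains to prove that $h_1h_2$ divides $P$ to all orders. Exchanging the indices $1,2$ is the substitution $(t,h_1,h_2)\mapsto(-t,h_2,h_1)$, and it fixes $U$, $V$ and $P$. So it suffices to show that $P=0$ when $h_1=0$.

**Step 3: a differential equation.** Set $h_1=0$ and $h=h_2=t-s$, and regard $t,s$ as the independent variables. Every term with nonempty first partition vanishes, because its corner box contributes the factor $h_1$. Thus $W^{\rm loc}=\tau_f(s)$, with $f(z)=(t-z)/z$.

The series $\tau=\tau_f$ satisfies the Toda equation (compare [Ok]):
$$\tau(z)\,\theta^2\tau(z)-(\theta\tau(z))^2=-\frac y{\epsilon^2}f(z)\,\tau(z+\epsilon)\,\tau(z-\epsilon). \tag{8}$$
Here is a proof. For indeterminates $r_i$, $i\in\mathbb Z$, put
$$\tau_N=\sum_\lambda \frac{y^{|\lambda|}}{H_\lambda^{2}}\prod_{\square\in\lambda}r_{N+c(\square)},\qquad g=\sum_{l\ge0}\frac{r_1\cdots r_l}{l!^2}\,y^l,\qquad D_N=\det(\theta^{i+j}g)_{0\le i,j<N}.$$
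By Cauchy–Binet and the hook formula, $D_N$ equals $\prod_{l=0}^{N-1}(y^lr_1\cdots r_l)$ times the part of $\tau_N$ with at most $N$ rows. The Desnanot–Jacobi identity reads $D_N\theta^2D_N-(\theta D_N)^2=D_{N+1}D_{N-1}$. Hence
$$\tau_N\theta^2\tau_N-(\theta\tau_N)^2=y\,r_N\,\tau_{N+1}\tau_{N-1}\pmod{y^N}.$$
Shifting the indices of the $r_i$ makes $N$ arbitrarily large, so the identity is exact. Substituting $r_i=-f(z+i\epsilon)/\epsilon^2$ and $N=0$ gives (8).

Now put $\log\tau=-F_\epsilon/\epsilon^2$ in (8) and let $\epsilon\to0$. We obtain $U_y=f(s)\exp(-F_{ss})$, where subscripts denote derivatives. Applying $\theta$ gives
$$yU_{yy}+U_yU_{ss}=0,\qquad U=(h/s)\,y+O(y^2). \tag{9}$$
These conditions determine $U=\sum U_ny^n$ uniquely, because they give $n(n-1)U_n=-\sum_{a+b=n}a\,U_a\,\partial_s^2U_b$.

**Step 4: its solution.** Consider
$$\Psi(x)=yx+\frac{(h-sx)^2}{4x(1+x)}=yx+\frac14\Big(\frac{h^2}x-\frac{t^2}{1+x}+s^2\Big).$$
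At $y=0$, the point $x=h/s$ is a nondegenerate critical point. It extends to a unique critical point $\xi\in\mathbb Q(t,s)[[y]]$. The critical value $\widetilde U=\Psi(\xi)=(h/s)y+O(y^2)$ satisfies
$$\widetilde U_y=\xi,\qquad\widetilde U_{yy}=-\frac1{\Psi_{xx}},\qquad\widetilde U_{ss}=\Psi_{ss}-\frac{\Psi_{sx}^2}{\Psi_{xx}}.$$
At $x=\xi$, the derivatives are
$$\Psi_{ss}=\frac{1+\xi}{2\xi},\qquad\Psi_{sx}=\frac h{2\xi^2},\qquad\Psi_{xx}=\frac{h^2}{2\xi^3}-\frac{t^2}{2(1+\xi)^3}.$$
Consequently
$$\Psi_{xx}\big(y\widetilde U_{yy}+\widetilde U_y\widetilde U_{ss}\big)=-y+\frac{h^2}{4\xi^2}-\frac{t^2}{4(1+\xi)^2}=-\Psi_x(\xi)=0.$$
By uniqueness in (9), $U=\widetilde U$, and so $V=\theta U=y\xi$.

The cubic $4x(1+x)(U-\Psi(x))=4x(1+x)(U-yx)-(h-sx)^2$ thus has a double root at $\xi$. Using $2sh=t^2-s^2-h^2$, the vanishing of its derivative reads
$$t^2-h^2-(1+2\xi)(s^2-4U)-8y\xi-12y\xi^2=0.$$
Multiplying by $y$ gives $P|_{h_1=0}=0$. ∎

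## 6. The projector vanishes

**Theorem 8.** *If $q=0$ and $\chi(\mathcal O_X)=1$, then $\pi=0$.*

### 6.1. Choice of a divisor

Fix an ample $A_0$. Choose a multiple $A$ so large that:

- $d:=d(A)\ge1$;
- each of the finitely many $L\equiv A$ has no higher cohomology;
- the class $x=A-K/2$ satisfies $x^2A_0^2>(KA_0/2)^2$.

Since $\chi(\mathcal O_X)=1$, every $L\equiv A$ has $\dim|L|=d$. So $\operatorname{Div}_A$ has the expected dimension, and by §3.1
$$\mathrm{SW}(L)>0\quad\text{for every }L\equiv A. \tag{10}$$

**Lemma 9.** *Suppose that $L_1,L_2$ are effective, $L_1+L_2\equiv2A$, and $d(L_1),d(L_2)\ge d$. Then $L_1\equiv L_2\equiv A$.*

*Proof.* Put $x_i=L_i-K/2$. Then $x_i^2=2d(L_i)+K^2/4\ge x^2>0$. The Hodge index theorem gives $|x_iA_0|>|KA_0|/2$, while effectivity gives $x_iA_0\ge-KA_0/2$. So both $x_i$ lie in the positive cone, and $x_1x_2\ge\sqrt{x_1^2x_2^2}\ge x^2$. But $(x_1+x_2)^2=4x^2$, so these last inequalities are equalities and $x_1^2=x_2^2=x^2$. This forces $x_1\equiv x_2$. ∎

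### 6.2. The relations

For $n\in\mathbb Z$, let $M_n$ be the Quot scheme of rank-two subsheaves $S\subset\mathcal O_X^2$ with $c_1(S)\equiv-2A$ and $\deg c_2(S)=A^2+n$. By Riemann–Roch, its virtual dimension is $4d+2n$.

Let $\mathbb G_m$ act on $\mathcal O_X^2$ with weights $w_1=0$ and $w_2=t$. Fixed families split as $S=S_1\oplus S_2$. So the fixed scheme is a disjoint union of products of two rank-one Quot schemes. The fixed part of $T^{\rm vir}$ is $\bigoplus_iR\mathrm{Hom}(S_i,Q_i)$. By (2), each fixed virtual class is a product of two classes (4).

It is therefore a sum of classes on the varieties
$$\mathbb P^{d(L_1)}\times\mathbb P^{d(L_2)}\times X^{[n_1]}\times X^{[n_2]},\qquad L_1+L_2\equiv2A,\quad n_1+n_2=n+A^2-L_1L_2.$$
Let $h_1,h_2$ be the hyperplane classes. On such a variety, $S_i$ is $I_i(-L_i)$ twisted by an equivariant line bundle of class $a_i=w_i-h_i$. The moving part of $T^{\rm vir}$ is the sum, over $i\ne j$, of:

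- $R\Gamma(L_i)-((K-L_i)^{[n_i]})^\vee$, twisted by $w_j-a_i$;
- $E_{ij}-R\Gamma(L_i-L_j)$, twisted by $a_j-a_i$.

Its inverse Euler class, multiplied by the two Euler classes from (4), is $C\,\Omega$, where
$$C=\frac{s^{\chi(L_1-L_2)}(-s)^{\chi(L_2-L_1)}}{(t+h_1)^{\chi(L_1)}(h_2-t)^{\chi(L_2)}}\in\widehat\Lambda.$$

For $\Phi\in\widehat\Lambda$, define
$$\mathcal L_n(\Phi)=\sum_{L_1+L_2\equiv2A}\mathrm{SW}(L_1)\,\mathrm{SW}(L_2)\ \Big[h_1^{d(L_1)}h_2^{d(L_2)}y^{\,n+A^2-L_1L_2}\Big]\big(C\,W_0\,\Phi\big). \tag{11}$$
The brackets extract a coefficient, and $C,W_0$ depend on $L_1,L_2$. The sum is finite, since the contributing $L_i$ are effective of bounded degree. Note that $\mathcal L_n(y\Phi)=\mathcal L_{n-1}(\Phi)$.

**Proposition 10.** *Suppose $\pi\ne0$. Then $\mathcal L_n(\Phi)=0$ for every homogeneous polynomial $\Phi$ in $t,\sigma,y,u,V$ of degree less than $4d+2n$.*

*Proof.* By the shift rule, it suffices to treat $\Phi=t^a\sigma^bu^cV^j$. On $M_n$ define the equivariant classes
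$$\hat\sigma=t-c_1(S|_o),\qquad\hat u=c_1(S|_o)^2-4c_2(S|_o),$$
where $S|_o$ is the derived restriction to $o\times M_n$. Consider the cycle-valued Donaldson-type invariant
$$\Gamma=\pi^{\otimes2j}_*\,\mathrm{pr}_{X^{2j}*}\Big(t^a\hat\sigma^b\hat u^c\prod_{l=1}^{2j}\mathrm{ch}_2(S)_l\cap\big([M_n]^{\rm vir}\times[X^{2j}]\big)\Big).$$
Since $M_n$ is proper, $\Gamma$ lies in $CH^*(X^{2j})[t]$. It is homogeneous of degree
$$a+b+2c+4j-(4d+2n)=2j+\deg\Phi-(4d+2n)<2j.$$
So its component in $CH^{2j}(X^{2j})[t^{\pm1}]$ is zero.

We compute the same component using (3). On the varieties above,
$$\hat\sigma=\sigma,\qquad\hat u=s^2-4\mu(o),\qquad\mathrm{ch}_2(S)=\tfrac12\sum_i(a_i-L_i)^2-[Z].$$
Expand the product over the $2j$ markings. A factor $a_i^2$ or $a_iL_i$ at any marking is killed by $\pi$. Suppose $r\ge1$ markings carry a factor $L_i^2$ and the others carry $[Z]$. By Proposition 6, that term has codimension at least $2r+(2j-r)>2j$ on $X^{2j}$. Hence only $[Z]_1\cdots[Z]_{2j}$ contributes.

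Inserting $\mu(o)$ amounts to restricting an extra marking to $o$. So Proposition 6 evaluates the sum over Hilbert schemes as $W_0(s^2-4U)^cV^jG_j$. Integration over the projective spaces extracts the coefficient of $h_1^{d(L_1)}h_2^{d(L_2)}$. We conclude that
$$\mathcal L_n(\Phi)\,G_j=0.$$
By Lemma 3, $G_j\ne0$. ∎

### 6.3. Proof of Theorem 8

Suppose $\pi\ne0$, and take $n=2d$. The polynomial $P^d$ has degree $4d<8d$, so Proposition 10 gives
$$\mathcal L_{2d}(P^d)=0.$$

On the other hand, $P^d=y^{2d}h_1^dh_2^dP_0^d$ by Proposition 7. So a pair $(L_1,L_2)$ contributes to (11) only if both are effective and $d(L_1),d(L_2)\ge d$. Lemma 9 then gives $L_1\equiv L_2\equiv A$.

For such a pair, the required coefficient is the constant term of $CW_0P_0^d$. We have $\chi(L_i)=d+1$ and $\chi(L_i-L_j)=1$, so $C$ has constant term $(-t^2)^{-d}$. Therefore
$$\mathcal L_{2d}(P^d)=24^d\,t^{-4d}\Big(\sum_{L\equiv A}\mathrm{SW}(L)\Big)^2.$$
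This is nonzero by (10), a contradiction. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* The Albanese map is surjective. By Roitman's theorem, completed by Milne for $p$-torsion, it is injective on torsion [Ro, Mi2]. So for (b) it suffices to show that its kernel vanishes after tensoring with $\mathbb Q$.

Suppose $q=0$. Theorem 8 gives $\pi=0$, so $\rho=b_2$ by (1). Since $\pi$ acts as the identity on zero-cycles of degree zero, (b) follows.

Suppose $q>0$. Here we follow the classical route of [BKL]. Both assertions are invariant under blowing up, so take $X$ minimal. We have $\chi(\mathcal O_X)=1-q\le0$. Surfaces of general type have $\chi(\mathcal O_X)>0$ in every characteristic (see [GSZ] for characteristic $p$). Abelian surfaces do not satisfy $\chi=1-q$. By the classification [BM], two cases remain.

- *$X$ is ruled or quasi-elliptic.* Then $X$ is rationally dominated by the product of a curve with $\mathbb P^1$. Its second cohomology is the pushforward of that of a blow-up of this product, so $\rho=b_2$.
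- *$X$ is elliptic and not ruled.* Then $K^2=0$, and $12\chi(\mathcal O_X)$ is the degree of the minimal discriminant of the Jacobian fibration [CD, Ch. V]. Hence $\chi=0$, $q=1$, $c_2=0$ and $b_2=2$. A fibre and an ample class give $\rho=2$. The discriminant has no zeros, so the $j$-invariant is constant. Thus $X$ is rationally dominated by a product of curves.

In both cases $X$ is dominated by a product of curves, so its motive is finite-dimensional [Ki]. Its transcendental summand $t_2(X)$ has cohomology of dimension $b_2-\rho=0$, and its Chow group is the rational Albanese kernel [KMP]. A finite-dimensional motive with zero cohomology is zero [Ki]. This proves (b). ∎

*Proof of Corollary 2.* By Theorem 1(a), the Galois-equivariant map $\operatorname{NS}(X_{\bar k})\otimes\mathbb Q_\ell\to H^2(X_{\bar k},\mathbb Q_\ell(1))$ is an isomorphism. Taking invariants gives the Tate conjecture. Over a finite field, the Tate conjecture for a surface implies finiteness of the Brauer group and the Artin–Tate formula [Ta2, Mi1]. The restriction $p\ne2$ in [Mi1] is removed by Illusie's de Rham–Witt theory, as Milne explains in his notes on that paper. ∎

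## References

- [BKL] S. Bloch, A. Kas, D. Lieberman, *Zero cycles on surfaces with $p_g=0$*, Compositio Math. 33 (1976).
- [BM] E. Bombieri, D. Mumford, *Enriques' classification of surfaces in char. $p$*, II, in Complex Analysis and Algebraic Geometry (1977); III, Invent. Math. 35 (1976).
- [Br] R. Brussee, *Probing moduli spaces of sheaves with Donaldson and Seiberg Witten invariants*, arXiv preprint, November 2006.
- [CD] F. Cossec, I. Dolgachev, *Enriques Surfaces I*, Birkhäuser, 1989.
- [EG] D. Edidin, W. Graham, *Localization in equivariant intersection theory and the Bott residue formula*, Amer. J. Math. 120 (1998).
- [EGL] G. Ellingsrud, L. Göttsche, M. Lehn, *On the cobordism class of the Hilbert scheme of a surface*, J. Algebraic Geom. 10 (2001).
- [Fo] J. Fogarty, *Algebraic families on an algebraic surface*, Amer. J. Math. 90 (1968).
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
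- [GNY] L. Göttsche, H. Nakajima, K. Yoshioka, *Donaldson = Seiberg–Witten from Mochizuki's formula and instanton counting*, Publ. RIMS 47 (2011).
- [GP] T. Graber, R. Pandharipande, *Localization of virtual classes*, Invent. Math. 135 (1999).
- [GSZ] Y. Gu, X. Sun, M. Zhou, *Slope inequalities and a Miyaoka–Yau type inequality*, J. Eur. Math. Soc. 25 (2023).
- [Gu] V. Guletskiĭ, *The Bloch conjecture*, arXiv:2512.12451.
- [GY] H. Guo, Z. Yang, *The Tate conjecture for surfaces of geometric genus one – embracing singularities*, arXiv:2501.18541.
- [HYZ] P. Hamacher, Z. Yang, X. Zhao, *On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics*, arXiv:2207.11904.
- [Ki] S. Kimura, *Chow groups are finite dimensional, in some sense*, Math. Ann. 331 (2005).
- [KMP] B. Kahn, J. Murre, C. Pedrini, *On the transcendental part of the motive of a surface*, LMS Lecture Note Ser. 344 (2007).
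- [Ma] K. Madapusi Pera, *The Tate conjecture for K3 surfaces in odd characteristic*, Invent. Math. 201 (2015).
- [Mi1] J. Milne, *On a conjecture of Artin and Tate*, Ann. of Math. 102 (1975), with the author's notes at jmilne.org.
- [Mi2] J. Milne, *Zero cycles on algebraic varieties in nonzero characteristic: Rojtman's theorem*, Compositio Math. 47 (1982).
- [Mo] T. Mochizuki, *Donaldson Type Invariants for Algebraic Surfaces*, Lecture Notes in Math. 1972, Springer, 2009.
- [MOP] A. Marian, D. Oprea, R. Pandharipande, *Segre classes and Hilbert schemes of points*, Ann. Sci. Éc. Norm. Supér. 50 (2017).
- [MW] G. Moore, E. Witten, *Integration over the $u$-plane in Donaldson theory*, Adv. Theor. Math. Phys. 1 (1997).
- [OAI] OpenAI, *Bloch's conjecture for surfaces with $p_g=0$*, preprint, 24 September 2026, github.com/openai/math, entry 040.
- [Ok] A. Okounkov, *Toda equations for Hurwitz numbers*, Math. Res. Lett. 7 (2000).
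- [OP] D. Oprea, R. Pandharipande, *Quot schemes of curves and surfaces: virtual classes, integrals, Euler characteristics*, Geom. Topol. 25 (2021).
- [Ro] A. Roitman, *The torsion of the group of 0-cycles modulo rational equivalence*, Ann. of Math. 111 (1980).
- [Ta1] J. Tate, *Endomorphisms of abelian varieties over finite fields*, Invent. Math. 2 (1966).
- [Ta2] J. Tate, *On the conjectures of Birch and Swinnerton-Dyer and a geometric analog*, Séminaire Bourbaki, Exp. 306 (1966).
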